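\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Or}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{{\rm i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ai}{Ai}

\numberwithin{equation}{section}
\newtheorem{result}{Result}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

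\title{Finite time corrections to all orders\\ in KPZ growth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove a complete asymptotic expansion around the Tracy-Widom law for the one-point distribution of the asymmetric exclusion process with step initial condition, of the totally asymmetric process with alternating initial condition, and of the flat and curved polynuclear growth models. It holds in weighted total variation, hence for all moments. For the asymmetric exclusion process the constants are absolute: every asymmetry and every position in the rarefaction fan is covered, down to the crossover to the KPZ equation. Each correction is a differential operator with polynomial coefficients applied to the limit law, as conjectured by Bornemann for polynuclear growth. The leading correction is explicit, and no shift or rescaling removes it. We also obtain complete expansions for the KPZ equation and, with no unproved hypothesis, for the longest increasing subsequence of a random permutation.
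\end{abstract}

\section{Introduction and results}
In a one-dimensional growth model of the Kardar-Parisi-Zhang (KPZ) class, the height above a point grows linearly in the time $t$ and fluctuates on the scale $t^{1/3}$. The limit law is the Tracy-Widom distribution $F_{\rm GUE}$ for curved growth and $F_{\rm GOE}$ for flat growth~\cite{TW94,TW96}. At the times reached in experiments~\cite{TS10}, deviations from these laws are still visible. We determine the deviations to all orders for the polynuclear growth (PNG) model and for the totally and partially asymmetric simple exclusion processes (TASEP and PASEP).

\medskip
\emph{First order.} For the KPZ equation, Sasamoto and Spohn~\cite{SS10a} found that the correction of order $t^{-1/3}$ is a shift. Ferrari and Frings~\cite{FF11} computed the corresponding shift for PNG, TASEP and PASEP. They showed, giving the main steps of the asymptotic analysis, that the remaining error is $\Or(t^{-2/3})$ for fixed parameters and bounded values of the rescaled height. Their statement on moments is conditional on a tail estimate. For PASEP, whose limit law is due to Tracy and Widom~\cite{TW09}, we know of no later refinement.

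\medskip
\emph{Higher orders.} More is known for PNG, through its equivalence with longest monotone subsequence problems. Baik and Jenkins~\cite{BJ13} found the term of order $t^{-2/3}$ in both geometries; see also~\cite{FM23}. Bornemann~\cite{Bor24,Bor23} obtained expansions in powers of $t^{-2/3}$ away from the left tail. Related expansions to all orders are in~\cite{YZ23,LMZ26}. Building on formulas of Shinault and Tracy~\cite{ST11}, Bornemann conjectured that the $j$th term is a combination of the first $2j$ derivatives of the limit law, with rational polynomials as coefficients. This \emph{linear form hypothesis} has been verified for ten terms in the curved case and proved for one in the flat case. The existing methods proceed term by term~\cite{Bor26,AB26}. For permutations of fixed size, the expansion of~\cite{Bor24} assumes a ``tameness hypothesis'' on certain complex zeros, and that of the mean and variance assumes a tail bound in addition.

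\medskip
The models are the following.

\emph{(a) PASEP and TASEP.} Particles on $\Z$ jump to the right at rate $p\in(\frac12,1]$ and to the left at rate $q=1-p$, and jumps onto occupied sites are suppressed. TASEP is the case $p=1$. We put
\begin{equation}
\gamma=p-q,\qquad \tau=q/p,\qquad a_m=\sum_{l\ge1}\frac{l^{m-1}\tau^l}{1-\tau^l}\quad(m\ge1).
\end{equation}
The \emph{step} initial condition is $x_k(0)=-k$, $k\ge1$. For an integer $x$ with $|x|<t$, let $N$ be the number of particles at sites $\ge x$ at time $t/\gamma$, so that the height is $h=2N+x$. We write
\begin{equation}
\xi=x/t,\qquad \rho=(1-\xi)/2,\qquad \chi=\rho(1-\rho).
\end{equation}
The \emph{alternating} initial condition is $x_k(0)=-2k$, $k\in\Z$. As in~\cite{FF11}, it is treated for TASEP only.

\emph{(b) PNG model.} Islands of height one nucleate on an initially flat interface with space-time intensity $2$, spread at unit speed and merge on contact. Nucleations occur everywhere for \emph{flat PNG}, and only in $\{|x|\le t\}$ for the \emph{PNG droplet}. We denote by $h_t$ the height at the origin. In the droplet, given that $n$ nucleations lie in the backward light cone, $h_t$ has the law of the length $\lambda_n$ of the longest increasing subsequence of a uniform permutation of $n$ letters.

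\medskip
\emph{Results.} Table~\ref{Tab} defines for each model a scale $\delta$, a rescaled variable $X$ and its limit law $F$. The centerings in the first four rows contain the shifts found in~\cite{FF11}. The variable $X$ lives on a lattice $I$ of spacing $\Delta$, where $\Delta=2\delta$ for flat PNG and $\Delta=\delta$ otherwise. Let $I^*=I+\Delta/2$. The small parameter is
\begin{equation}
\e=\delta/\gamma,
\end{equation}
with the convention $\gamma=1$, $\tau=a_m=0$ for all models other than PASEP.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Model & $\delta$ & $X/\delta$ & $F$ & $A$ & $B$\\ \hline
PASEP, step & $(\chi^2t)^{-1/3}$ & $\rho^2t+a_1-\frac12-N$ & $F_{\rm GUE}$ & $\frac{1+3\xi^2}{30}$ & $\frac{a_2}{2}-\frac{2+\xi^2}{40}$\\
TASEP, alternating & $2t^{-1/3}$ & $\frac t2-\frac12-x_0(t)$ & $F_{\rm GOE}$ & $\frac1{30}$ & $-\frac1{10}$\\
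PNG droplet & $t^{-1/3}$ & $h_t-2t-\frac12$ & $F_{\rm GUE}$ & $-\frac1{60}$ & $-\frac1{10}$\\
Flat PNG & $(2t)^{-1/3}$ & $2h_t-4t$ & $F_{\rm GOE}$ & $-\frac1{60}$ & $-\frac15$\\
Permutations & $n^{-1/6}$ & $\lambda_n-2\sqrt n-\frac12$ & $F_{\rm GUE}$ & $-\frac1{60}$ & $-\frac35$\\ \hline
\end{tabular}
\caption{Scalings, limit laws, and the coefficients $A,B$ of the leading correction.}\label{Tab}
\end{table}

\begin{result}\label{R1}
There are an absolute constant $\e_0>0$ and, for each model, differential operators $L_2,L_3,\dots$ with the following property. Put $F^{[m]}=F+\sum_{j=2}^m\delta^jL_jF$. If $\e\le\e_0$, then for every $m\ge1$,
\begin{equation}\label{TV}
\sum_{s\in I}(1+|s|)^m\,\Bigl|\Pb(X=s)-F^{[m]}(s+\tfrac\Delta2)+F^{[m]}(s-\tfrac\Delta2)\Bigr|\le C_m\,\e^{m+1},
\end{equation}
and consequently
\begin{equation}\label{CDF}
\bigl|\Pb(X<s)-F^{[m]}(s)\bigr|\le C_m\,\e^{m+1}(1+|s|)^{-m},\qquad s\in I^*.
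\end{equation}
The constant $C_m$ depends on $m$ only. In particular it does not depend on $p$, $x$ or $t$.
\end{result}

Thus $p$ may tend to $\frac12$ and $\xi$ may tend to $\pm1$ in any way that keeps $\gamma^3\chi^2t$ large. The position of a tagged particle is treated in Corollary~\ref{CorTag}.

\begin{result}\label{R2}
The operators have the form $L_j=\sum_{i=1}^jc_{j,i}(s)\,\partial_s^i$. For PASEP the coefficients lie in $\Q[s,\xi^2,a_2,\dots,a_j]$, and for the other models in $\Q[s]$. If $\tau=0$, then $L_j=0$ for odd $j$. With $A,B$ from Table~\ref{Tab},
\begin{equation}\label{L23}
L_2=A\,s^2\partial_s+B\,\partial_s^2,\qquad L_3=\tfrac16a_3\,\partial_s^3 .
\end{equation}
\end{result}

For the last three rows of the table this is the linear form hypothesis to all orders. In these rows the values of $A$ and $B$ are those of~\cite{BJ13,Bor24}.

The next result identifies the exact rate of convergence, even if the centering and the scale are fitted freely.

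\begin{result}\label{R3}
There are absolute constants $c,C,\e_1>0$ such that, for $\e\le\e_1$,
\begin{equation}
c\,\e^2\le\inf_{u>0,\ v\in\R}\ \sup_{s\in I^*}\bigl|\Pb(X<s)-F(us+v)\bigr|\le C\e^2 .
\end{equation}
\end{result}

So the rate $t^{-2/3}$ of~\cite{FF11} is optimal for every $p$. There is an asymmetry at which the first order shift $2a_1-1$ of the height vanishes~\cite{FF11}, but none at which the second order term does.

\begin{result}\label{R4}
For every polynomial $f$ and every $m$,
\begin{equation}\label{Mom}
\E f(X)=\int_\R\int_{-1/2}^{1/2}f(s+\Delta u)\,\dx u\,\dx F^{[m]}(s)+\Or(\e^{m+1}),
\end{equation}
with a constant depending only on $f$ and $m$. In particular, if $\zeta$ has law $F$,
\begin{equation}\label{MeanVar}
\begin{aligned}
\E X&=\E\zeta-A\,\E(\zeta^2)\,\delta^2+\Or(\e^4),\\
\Var X&=\Var\zeta+2\bigl(B-A\Cov(\zeta,\zeta^2)\bigr)\delta^2+\tfrac1{12}\Delta^2+\Or(\e^4).
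\end{aligned}
\end{equation}
\end{result}

For instance, the refinement
$\E\lambda_n=2\sqrt n+\E(\zeta)\,n^{1/6}+\frac12+\frac1{60}\E(\zeta^2)\,n^{-1/6}+\Or(n^{-1/2})$
of the theorem of Baik, Deift and Johansson~\cite{BDJ99}, derived conditionally in~\cite{Bor24}, holds unconditionally.

Finally, the uniformity in $p$ lets us pass to the KPZ equation. Let $\mathcal Z$ solve $\partial_T\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot W$, with space-time white noise $\dot W$ and a unit Dirac mass as initial condition. Let $\gamma_{\rm E}$ be Euler's constant.

\begin{result}\label{R5}
Let $X_T=(2/T)^{1/3}(\ln\mathcal Z(T,0)+T/24+\gamma_{\rm E})$. There are differential operators $\widetilde L_j$ with polynomial coefficients, starting with $\widetilde L_2=\frac{\pi^2}{12}\partial_s^2$, such that for every $m$, uniformly in $s\in\R$ as $T\to\infty$,
\begin{equation}
\Pb(X_T\le s)=F_{\rm GUE}(s)+\sum_{j=2}^m(2/T)^{j/3}\,\widetilde L_jF_{\rm GUE}(s)+\Or\bigl(T^{-(m+1)/3}(1+|s|)^{-m}\bigr).
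\end{equation}
\end{result}

\emph{Method.} We write each distribution function as a series of contour integrals with a Cauchy-type interaction. The corrections are then averages of power sums, and integration by parts reduces these to derivatives of $F$. Such loop equations are standard for matrix integrals, including ones with these interactions~\cite{AM91,Kos89}, and a different version was applied to the Airy determinant in~\cite{ASvM95}. For PASEP we start from the formula and the star-shaped contours of~\cite{TW09}. Ramanujan's sum was applied to that formula in~\cite{SS10b}, and was combined with the Frobenius determinant for $q$-TASEP in~\cite{IS19}. Our contour for the auxiliary variable $\mu$ is modelled on the one in~\cite{ACQ11}. One tail is controlled through an identity of Borodin and Olshanski~\cite{BO17}.

\section{Strategy and form of the corrections}
This section derives Results~\ref{R1}--\ref{R4} from two properties, (A) and (B), which are checked in Sections~\ref{SectPNG} and~\ref{SectPASEP}. Permutations need a small modification, given in Section~\ref{SectLIS}.

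Throughout, $\e$ is smaller than a suitable absolute constant, and $c,C$ are positive absolute constants that may change from line to line. Constants in $\Or(\cdot)$ may also depend on the order of the expansion, and $\Or(\e^\infty)$ means $\Or(\e^m)$ for every $m$. We set $\beta=2$ in the curved cases ($F=F_{\rm GUE}$) and $\beta=1$ in the flat ones.

For PASEP, $X=\frac\delta2\bigl(\frac{1+\xi^2}{2}t+2a_1-1-h\bigr)$. By particle-hole symmetry its law is even in $\xi$, and so are the operators $L_j$ constructed below. We may therefore assume $\xi\ge0$. We write $\kappa=-\ln\tau$ and $(u;\tau)_\infty=\prod_{j\ge0}(1-u\tau^j)$. Then
\begin{equation}\label{params}
\kappa\ge2\gamma,\qquad \gamma\le1-\tau\le2\gamma,\qquad a_m\le m!\,(2/\gamma)^m\quad(m\ge2).
\end{equation}
The last bound follows from $a_m=\sum_l l^{m-1}/(e^{\kappa l}-1)$ and $e^u-1\ge ue^{u/4}(u/4)^{m-2}/(m-2)!$.

We also use the following standard consequences of the Painlev\'e~II formulas for $F$~\cite{TW94,TW96}. The density $F'$ is positive, $-\ln F'(s)$ is of order $s^{3/2}$ as $s\to+\infty$, and for $i\ge1$,
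\begin{equation}\label{TWtails}
F^{(i)}(s)=\Or(\phi(s)),\qquad \phi(s)=e^{-cs^{3/2}}\ \ (s\ge0),\qquad \phi(s)=e^{-c|s|^3}\ \ (s\le0).
\end{equation}

\subsection{A common integral formula}
Let $\Psi(z)=2(\sinh z-z)$ for PNG. For the exclusion process let
\begin{equation}\label{Psi}
\Psi(z)=\int_0^zy(u)^2\,\dx u,\qquad y(z)=\frac{2\tanh(z/2)}{1-\xi\tanh(z/2)}=\frac{e^z-1}{1+\rho(e^z-1)},
\end{equation}
where $\xi=0$ in the alternating case. In the strip $|\Im z|\le\pi$ this function is singular only at $z_*=\ln\frac{1-\rho}\rho+\I\pi$ and at $\bar z_*$. In all cases $\Psi$ is uniformly bounded on the unit disc, so $\Psi(z)=z^3/3+\sum_{m\ge4}\sigma_mz^m$ with $|\sigma_m|\le C$. One finds
\begin{equation}\label{sigma}
(\sigma_4,\sigma_5)=(0,\tfrac1{60})\ \text{ for PNG},\qquad(\sigma_4,\sigma_5)=\bigl(\tfrac\xi4,\tfrac{9\xi^2-2}{60}\bigr)\ \text{ for \eqref{Psi}}.
\end{equation}
Our contours are horizontal translates of a curve on which $\Re\Psi=0$. The next lemma is proved in Appendix~\ref{AppContour}.

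\begin{lem}\label{LemContour}
There is an even, $2\pi$-periodic Lipschitz function $r$ such that $|r'|\le Ce^{|r|}$, $|r(\theta)|\le C\theta^2$ for $|\theta|\le c$, and
\begin{equation}\label{descent}
\pm\Re\Psi\bigl(r(\theta)\pm\eta+\I\theta\bigr)\le C\eta^3-c\,\eta\,\bigl(\theta^2+|r(\theta)|\bigr),\qquad|\theta|\le\pi,\quad0<\eta\le c.
\end{equation}
For PNG and for $\xi=0$ one has $r=0$. For \eqref{Psi} one has $r(\pi)=\Re z_*$.
\end{lem}

Let $\Gamma_\pm$ be the path $\theta\mapsto r(\theta)\pm\eta+\I\theta$, $-\pi\le\theta\le\pi$. For $z,w\in\C^k$ put $S=\sum_i(z_i-w_i)$ and
\begin{equation}
\begin{aligned}
E_\tau(u)&=2\sinh(u/2)\,\frac{(\tau e^u;\tau)_\infty(\tau e^{-u};\tau)_\infty}{(\tau;\tau)_\infty^2},\\
\D_\tau(z,w)&=\frac{\prod_{i<j}E_\tau(z_i-z_j)E_\tau(w_j-w_i)}{\prod_{i,j}E_\tau(z_i-w_j)}.
\end{aligned}
\end{equation}
Let $\D$ be the same product with $E_\tau(u)$ replaced by $u$. Cauchy's identity says that $\D=\det[1/(z_i-w_j)]$ and $\D_0=\det[1/E_0(z_i-w_j)]$. The formula for the curved cases is
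\begin{equation}\label{curved}
\begin{gathered}
\Pb(X<s)=\sum_{k\ge0}\frac{(-1)^k}{(2\pi\I)^{2k}}\int_{\Gamma_+^k}\dx z\int_{\Gamma_-^k}\dx w\ V_k\prod_{i=1}^k\frac{e^{\delta^{-3}\Psi(z_i)-sz_i/\delta}}{e^{\delta^{-3}\Psi(w_i)-sw_i/\delta}},\\
V_k=\frac1{k!^2}\,\frac{e^{a_1S}(\tau e^S;\tau)_\infty}{(\tau;\tau)_\infty}\,\D_0(z,w)\,\D_\tau(z,w),
\end{gathered}
\end{equation}
and for the flat cases it is
\begin{equation}\label{flat}
\Pb(X<s)=\sum_{k\ge0}\frac{(-1)^k}{(2\pi\I)^{k}}\int_{\Gamma_+^k}\dx z\ V_k\prod_{i=1}^ke^{\delta^{-3}\Psi(z_i)-sz_i/\delta},\qquad V_k=\frac{\D_0(z,-z)}{k!}.
\end{equation}
We denote by $\theta_1,\dots,\theta_{\beta k}$ the imaginary parts of the integration variables. The two properties are:
\begin{itemize}
\item[(A)] For $0<\eta\le\delta$ and $s\in I^*$ with $|s|\le1/\delta$, formula \eqref{curved} or \eqref{flat} holds, and on the contours
\begin{equation}\label{boundV}
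|V_k|\le k^{-k/4}\prod_{i=1}^{\beta k}\Bigl(C\eta^{-1}e^{C\gamma^{-2}|r(\theta_i)|}\Bigr),\qquad k\ge1.
\end{equation}
\item[(B)] $\E|X|^m=\Or(\e^{-6m})$ for every $m$.
\end{itemize}

\begin{prop}\label{PropMain}
Properties {\rm(A)} and {\rm(B)} imply Result~\ref{R1}, with the operators defined in Section~\ref{SectForm}.
\end{prop}

\subsection{On the form of the corrections (Result~\ref{R2})}\label{SectForm}
For $\beta=2$ let $P_m=\sum_i(Z_i^m-W_i^m)$. For $\beta=1$ let $P_m=\sum_iZ_i^m$ if $m$ is odd and $P_m=0$ if $m$ is even. In both cases $P_0=0$. For a polynomial $Q$ in the $P_m$ define a function of $s$ by
\begin{equation}\label{bracket}
\av Q=\sum_{k\ge0}\frac{(-1)^k}{k!^\beta\,(2\pi\I)^{\beta k}}\int Q\,e^{P_3/3-sP_1}\times
\begin{cases}\D(Z,W)^2\,\dx Z\,\dx W,&\beta=2,\\ \D(Z,-Z)\,\dx Z,&\beta=1.\end{cases}
\end{equation}
The contours are the upward lines $\Re Z_i=\alpha$ and $\Re W_i=-\alpha$, for any $\alpha>0$. Since $1/(Z-W)=\int_0^\infty e^{-xZ}e^{xW}\dx x$, Gram's inequality gives
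\begin{equation}\label{Gram}
|\D(Z,W)|\le\alpha^{-k}\qquad\text{if }\Re Z_i\ge\alpha/2\text{ and }\Re W_i\le-\alpha/2\text{ for all }i.
\end{equation}
Hence \eqref{bracket} converges absolutely and can be differentiated termwise.

Let $\mathcal A_s$ be the operator on $L^2(\R_+)$ with kernel $\Ai(x+x'+s)$. Then $F_{\rm GUE}(s)=\det(1-\mathcal A_s^2)$ by~\cite{TW94} and $F_{\rm GOE}(s)=\det(1-\mathcal A_s)$ by~\cite{FS05}. Insert $\Ai(x)=\frac1{2\pi\I}\int e^{Z^3/3-xZ}\dx Z$ in the Fredholm series and integrate over the real variables. This gives $\av1=F$, and therefore
\begin{equation}\label{P1}
\av{P_1^i}=(-1)^iF^{(i)}.
\end{equation}

\begin{lem}\label{LemLoop}
Let $m\ge2$, with $m$ odd if $\beta=1$. Then
\begin{equation}\label{loop}
\av{P_mQ}=s\av{P_{m-2}Q}-\frac2\beta\sum_{\substack{i+j=m-3\\ i,j\ge1}}\av{P_iP_jQ}-\sum_{j\ge1}j\,\Bigl\langle P_{j+m-3}\frac{\partial Q}{\partial P_j}\Bigr\rangle .
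\end{equation}
\end{lem}
\begin{proof}
Put $n=m-2$ and let $x$ run over the integration variables of the $k$th term. The integrand has Gaussian decay, so $\sum_x\partial_x(x^n\cdot\text{integrand})$ integrates to zero. The vector field $\sum_xx^n\partial_x$ maps $P_j$ to $jP_{j+n-1}$, and so maps $P_3/3-sP_1$ to $P_m-sP_{m-2}$. It remains to add its divergence to its action on the logarithm of the Cauchy factor.

For $\beta=2$ set $e_x=1$ for the $Z_i$ and $e_x=-1$ for the $W_i$. Then $\D^2=\pm\prod_{x\ne x'}(x-x')^{e_xe_{x'}}$, and the sum in question is
\[
\sum_{x,x'}e_xe_{x'}\frac{x^n-x'^n}{x-x'}=\sum_{i+j=n-1}P_iP_j .
\]
The diagonal terms, read as $nx^{n-1}$, are the divergence. For $\beta=1$ the Cauchy factor is $\pm\prod_{x\ne x'}(x-x')/\prod_{x,x'}(x+x')$ and $n$ is odd, so we get
\[
\sum_{x,x'}\Bigl(\frac{x^n-x'^n}{x-x'}-\frac{x^n+x'^n}{x+x'}\Bigr)=2\sum_{i+j=n-1}P_iP_j .\qedhere
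\]
\end{proof}

Give $P_m$ the \emph{weight} $(m+3)/4$ if $m$ is odd and $m/4$ if $m$ is even, and extend the weight additively to monomials.

\begin{cor}\label{CorLinear}
If $Q$ is a non-constant monomial of weight at most $j$, then $\av Q=\sum_{i=1}^jc_i(s)F^{(i)}(s)$ with $c_i\in\Z[s]$.
\end{cor}
\begin{proof}
Apply \eqref{loop} to the factor of largest index, as long as this index is at least $2$. Each step lowers the sum of the indices, so we end with powers of $P_1$. No constant monomial appears, because $P_0=0$. The replacements are $P_m\to P_{m-2}$, $P_{i+l+3}\to P_iP_l$ and $P_mP_l\to P_{m+l-3}$. Going through the parities of the indices, one sees that none of them increases the weight. As $P_1$ has weight $1$, \eqref{P1} finishes the proof.
\end{proof}

Now substitute $z=\delta Z$, $w=\delta W$ in \eqref{curved} or \eqref{flat}. Near the origin the integrand becomes that of $\av{e^{\cH(\delta)}}$, where
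\begin{equation}\label{H}
\cH(u)=\sum_{m\ge4}\sigma_mu^{m-3}P_m-\sum_{m\ge2}\frac{a_m}{m!}(uP_1)^m+\frac2\beta\sum_{m=2,4,\dots}\Bigl(\frac{{\rm B}_m}m-a_m\Bigr)u^m\sum_{i+j=m}\frac{(-1)^jP_iP_j}{i!\,j!}
\end{equation}
and ${\rm B}_m$ are the Bernoulli numbers. Indeed,
\[
\ln\frac{(\tau e^u;\tau)_\infty}{(\tau;\tau)_\infty}=-\sum_{m\ge1}a_m\frac{u^m}{m!},\qquad
\ln\frac{E_\tau(u)}u=\sum_{m=2,4,\dots}\Bigl(\frac{{\rm B}_m}m-2a_m\Bigr)\frac{u^m}{m!},
\]
and $\ln(\D_\tau/\D)=\frac12\sum_{x,x'}e_xe_{x'}\ln\frac{E_\tau(x-x')}{x-x'}$ is expanded by the binomial theorem. For $\beta=1$ one sets $W=-Z$, which doubles the odd power sums and cancels the even ones.

Write $e^{\cH(u)}=\sum_ju^jQ_j$. We define $L_j$ by $L_jF=\av{Q_j}$, evaluated through Corollary~\ref{CorLinear}. The weight of $P_m$ is at most $m$, and at most $m-3$ for $m\ge4$. So the monomials of $Q_j$ have weight at most $j$, and $L_j$ has the form stated in Result~\ref{R2}. Moreover, if $a_m$ is given degree $m$, then $Q_j$ has degree at most $j$. By \eqref{params} and \eqref{TWtails}, $\delta^jQ_j$ has coefficients $\Or(\e^j)$ and
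\begin{equation}\label{sizeL}
\delta^j\,\partial_s^iL_jF(s)=\Or(\e^j\phi(s)),\qquad i\ge0,\ j\ge1.
\end{equation}

For $\beta=2$, the substitution $(Z,W)\to(-W,-Z)$ preserves \eqref{bracket} and multiplies $P_m$ by $(-1)^{m+1}$. Monomials that change sign have zero average, and we discard them before reducing. Since $\sigma_m(-\xi)=(-1)^{m+1}\sigma_m(\xi)$, the remaining ones have coefficients even in $\xi$. If $\tau=0$, the substitution multiplies $Q_j$ by $(-1)^j$, so $L_j=0$ for odd $j$. For $\beta=1$ the same holds because $\cH$ is even in $u$.

In general this symmetry gives $L_1=0$ and $\av{Q_3}=-\frac16a_3\av{P_1^3}$. Further,
\[
Q_2=\sigma_5P_5+\tfrac12\sigma_4^2P_4^2+\bigl(\tfrac{a_2}2-\tfrac1{6\beta}\bigr)P_1^2 .
\]
From \eqref{loop} we get $\av{P_3}=-sF'$ and $\av{P_5}=-s^2F'-\frac2\beta F''$. For $\beta=2$ we also get $\av{P_2P_4}=4sF'$ and $\av{P_4^2}=8s^2F'+4F''$. Hence \eqref{L23} holds with
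\[
A=4\sigma_4^2-\sigma_5,\qquad B=2\sigma_4^2-\tfrac2\beta\bigl(\sigma_5+\tfrac1{12}\bigr)+\tfrac{a_2}2,
\]
and \eqref{sigma} gives the first four rows of Table~\ref{Tab}.

\subsection{On the remainder (Result~\ref{R1})}
The quantities $\Pb(X<s)$ and $\Delta^{-1}\Pb(X=s+\frac\Delta2)$ are given by the same series, with the extra factor
\[
\iota=1,\qquad\text{respectively}\qquad\iota=(e^{-\Delta P_1}-1)/\Delta .
\]
We treat both at once. This is needed because $\Delta$ can be smaller than any power of $\e$.

\begin{lem}\label{LemBound}
Assume {\rm(A)}. Let $0<\alpha\le1$ and $s\in I^*$ satisfy $\e^2+(1+|s|)\delta\le c\alpha$. Take $\eta=\alpha\delta$ and $\theta_i=\delta Y_i$. In the variables $Y_i$, the $k$th integrand times $\iota$ has modulus at most
\begin{equation}\label{apriori}
k^{-k/4}\prod_{i=1}^{\beta k}\bigl(C\alpha^{-2}e^{-\alpha s-c\alpha Y_i^2}\bigr).
\end{equation}
\end{lem}
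\begin{proof}
Write $r_i=|r(\theta_i)|$. By Lemma~\ref{LemContour}, the exponential factor of the $i$th variable is at most
\[
C\exp\bigl(-\alpha s-c\alpha Y_i^2-c\alpha\delta^{-2}r_i+|s|\delta^{-1}r_i\bigr),
\]
and its Jacobian is at most $C\delta e^{r_i}$. Also
$|\iota|\le\max\{1,|P_1|e^{\Delta|\Re P_1|}\}\le\prod_iC(2+|Y_i|)e^{3r_i/\delta}$.
Multiply these bounds by \eqref{boundV}. Since $\gamma^{-2}=\e^2\delta^{-2}$, the assumption makes the total coefficient of $r_i$ negative. The factor $2+|Y_i|$ is absorbed by half of the Gaussian, at the cost $C\alpha^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropMain}]
Put
\[
\ell=\sqrt{\ln(1/\e)},\qquad\alpha=1/\ell,\qquad R=\e^{-1/10}.
\]
In Steps 1--3 we fix an order $J$ and take $s\in I^*\cap[-\ell,\ell^2]$. Then Lemma~\ref{LemBound} applies, and $e^{-\alpha s}\le e$.

\emph{Step 1: localization.} The integral of \eqref{apriori} is at most $k^{-k/4}(C\ell^5)^k$, so the terms with $k>R$ sum to $\Or(\e^\infty)$. The regions where some $|Y_i|>R$ contribute at most
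\[
e^{-c\alpha R^2}\sum_kk^{-k/4}(C\ell^5)^k\le e^{-cR^2/\ell+C\ell^{20}}=\Or(\e^\infty).
\]

\emph{Step 2: Taylor expansion.} In what remains, $|r(\theta_i)|/\delta\le C\delta R^2\le\alpha/2$. So $\Re Z_i$ and $-\Re W_i$ lie in $[\alpha/2,2\alpha]$, and $|P_m|\le(2R)^{m+1}$. By \eqref{params}, the coefficient of $u^j$ in \eqref{H} is at most $(C_0R^5/\gamma)^j$ with $C_0$ absolute. Hence $|\cH(u)|\le1$ for $|u|\le\gamma/(2C_0R^5)$, and Cauchy's estimate gives
\begin{equation}\label{Taylor}
e^{\cH(\delta)}=\sum_{j=0}^J\delta^jQ_j+\Or\bigl((\e R^5)^{J+1}\bigr),\qquad \e R^5=\e^{1/2}.
\end{equation}
Each variable contributes at most $Ce^{-\alpha Y^2/2}$ to $|e^{P_3/3-sP_1}|$. By \eqref{Gram}, the measure that multiplies $\iota\,e^{\cH(\delta)}$ therefore has total variation at most
\[
\sum_k\frac{(C\alpha^{-3/2})^{\beta k}}{k!^\beta}\le e^{C\ell^{3/2}}=\Or(\e^{-1/4}).
\]
As $\Re P_1\ge0$, we have $|\iota|\le1+|P_1|=\Or(\e^{-1/5})$. So the remainder in \eqref{Taylor} contributes $\Or(\e^{J/2})$.

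\emph{Step 3: completion of the contours.} In the polynomial terms, prolong each truncated contour by two vertical half-lines and restore the terms $k>R$. The Gaussian bound, \eqref{Gram} and $|\iota|\le1+|P_1|$ still hold, so the change is $\Or(\e^\infty)$. Straightening the contours produces the averages \eqref{bracket}. Thus, for $s\in I^*\cap[-\ell,\ell^2]$,
\begin{equation}\label{window}
\begin{aligned}
\Pb(X<s)&=F^{[J]}(s)+\Or(\e^{J/2}),\\
\Pb(X=s+\tfrac\Delta2)&=F^{[J]}(s+\Delta)-F^{[J]}(s)+\Or(\Delta\,\e^{J/2}).
\end{aligned}
\end{equation}

\emph{Step 4: the tails.} Near the two ends of the window, $\phi\le e^{-c\ell^3}=\Or(\e^\infty)$. Since $J$ is arbitrary, \eqref{window}, \eqref{TWtails} and \eqref{sizeL} give
\begin{equation}\label{outside}
\Pb\bigl(X\notin[-\ell+1,\ell^2-1]\bigr)=\Or(\e^\infty).
\end{equation}
So far only (A) has been used. By (B) and the Cauchy-Schwarz inequality, the expectation of $(1+|X|)^m$ on this event is $\Or(\e^\infty)$. The corresponding sum for $F^{[m]}$ is $\Or(\e^\infty)$ by \eqref{TWtails} and \eqref{sizeL}. Inside the window we sum the second line of \eqref{window} with $J=2m+4$, and drop the terms $m<j\le J$ by \eqref{sizeL}. This proves \eqref{TV}. Summing over the lattice points on the side of $s$ away from the origin gives \eqref{CDF}.
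\end{proof}

\subsection{On the rate and the moments (Results~\ref{R3} and~\ref{R4})}
\begin{proof}[Proof of Result~\ref{R3}]
The upper bound is \eqref{CDF} with $m=1$. If the lower bound fails, there is a sequence of parameters with $\e\to0$, and there are $u,v$ along it, such that uniformly on $I^*$
\[
F(us+v)-F(s)=\e^2\bigl(\gamma^2A\,s^2F'(s)+\gamma^2B\,F''(s)\bigr)+o(\e^2).
\]
Taking lattice points near $0$ and $1$ and using $F'>0$, we see that $u-1$ and $v$ are $\Or(\e^2)$. Along a subsequence, $\gamma^2A$, $\gamma^2B$, $(u-1)/\e^2$ and $v/\e^2$ have limits $A_0,B_0,u_0,v_0$. Then
\[
(A_0s^2-u_0s-v_0)F'(s)+B_0F''(s)=0,\qquad s\in\R .
\]
If $B_0\ne0$, then $\ln F'$ is a polynomial, contrary to its behaviour at $+\infty$. So $B_0=0$, and hence $A_0=0$. As $|A|\ge\frac1{60}$, this forces $\gamma\to0$. But as $\gamma\to0$ we have $\kappa/\gamma\to2$ and, by convergence of Riemann sums,
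\begin{equation}\label{amlimit}
\kappa^ma_m\to\int_0^\infty\frac{x^{m-1}}{e^x-1}\,\dx x\qquad(m\ge2).
\end{equation}
Thus $B_0=\pi^2/48$, a contradiction.
\end{proof}

\begin{proof}[Proof of Result~\ref{R4}]
By \eqref{sizeL} we may assume $m\ge\deg f$. Then \eqref{TV} gives $\E f(X)=\Delta\sum_{s\in I}g(s)+\Or(\e^{m+1})$, where $g(s)=f(s)\int_{-1/2}^{1/2}(F^{[m]})'(s+\Delta u)\,\dx u$. The Schwartz seminorms of $g$ are uniformly bounded. By Poisson summation, the Riemann sum equals $\int g+\Or(\Delta^{m+1})$, which is \eqref{Mom}. Taking $m=3$ and integrating by parts gives \eqref{MeanVar}, since $L_3$ does not affect the first two moments.
\end{proof}

\section{PNG and TASEP}\label{SectPNG}
TASEP with step initial condition is included in Section~\ref{SectPASEP}. Here we treat the other models with $\tau=0$.

\begin{prop}
Properties {\rm(A)} and {\rm(B)} hold for flat PNG, for the PNG droplet and for TASEP with alternating initial condition.
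\end{prop}

In these cases $r=0$, so the entries of the determinant $\D_0$ are bounded by $1/(2\eta)$ on the contours. Hadamard's inequality gives $|\D_0|\le k^{k/2}(2\eta)^{-k}$, and \eqref{boundV} follows. Property (B) holds because $h_t$ and $x_0(t)$ are nonnegative and are dominated by Poisson variables of means $2t^2$ and $t$. It remains to derive \eqref{curved} or \eqref{flat}. The integer thresholds $H$ below are positive when $|s|\le1/\delta$.

\subsection{Flat PNG}
By~\cite{BFS08}, $\Pb(h_t\le H)=\det(1-K)$ on $\ell^2(\{x>H\})$, with the Bessel kernel
\[
K(x,x')=J_{x+x'}(4t)=\frac1{2\pi\I}\int_{\Gamma_+}e^{4t\sinh z-(x+x')z}\,\dx z .
\]
In the Fredholm series we sum over the $x$'s, using
$\sum_{x>H}e^{-x(z+z')}=e^{-(H+1/2)(z+z')}/E_0(z+z')$.
This produces $\D_0(z,-z)$ and the weight $e^{4t\sinh z-(2H+1)z}$ for each variable. It is \eqref{flat} with $s=\delta(2H+1-4t)$.

\subsection{PNG droplet}
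By~\cite{PS02}, $\Pb(h_t\le H)=\det(1-\mathcal J^2)$, where $\mathcal J(i,j)=J_{H+1+i+j}(2t)$ for $i,j\ge0$. Write the first factor $\mathcal J$ as an integral over $z\in\Gamma_+$ as above. For the second use $J_x(2t)=\frac1{2\pi\I}\int_{\Gamma_-}e^{-2t\sinh w+xw}\dx w$. By the Cauchy-Binet formula, the sums over the two sets of indices give $\det[1/(1-e^{w_j-z_i})]^2=e^S\D_0^2$. Hence
\begin{equation}\label{droplet}
\Pb(h_t\le H)=\sum_{k\ge0}\frac{(-1)^k}{k!^2(2\pi\I)^{2k}}\int_{\Gamma_+^k}\dx z\int_{\Gamma_-^k}\dx w\ \D_0(z,w)^2\prod_{i=1}^k\frac{e^{2t\sinh z_i-Hz_i}}{e^{2t\sinh w_i-Hw_i}},
\end{equation}
which is \eqref{curved} with $s=\delta(H-2t)$.

\subsection{TASEP with alternating initial condition}
By~\cite{BFPS07}, in the form quoted in~\cite{FF11}, $\Pb(x_0(t)\ge H)=\det(1-K)$ on $\ell^2(\{x<H\})$, with
\[
K(x,x')=-\frac1{2\pi\I}\oint e^{t(1-2v)}\frac{v^{x'}}{(1-v)^{x+1}}\,\dx v,
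\]
where $v$ runs counterclockwise over a small circle around $1$. On this circle
\[
\sum_{x<H}\frac{v^x}{(1-v')^{x+1}}=\frac{v^H}{(1-v')^H}\,\frac1{v+v'-1}.
\]
Substitute $v=e^z/(1+e^z)$ with $\Re z$ large. An upward path in $z$ is clockwise in $v$, which absorbs the minus sign. One checks that $\det[1/(v_i+v_j-1)]\prod_i\dx v_i=\D_0(z,-z)\prod_i\dx z_i$, and that each variable has the weight $e^{-t\tanh(z/2)+Hz}$. The integrand is periodic and analytic in $\Re z_i>0$, so we can move the contours to $\Gamma_+$. Since $\Psi(z)=4z-8\tanh(z/2)$, we obtain \eqref{flat} with $s=\delta(t/2-H)$. This completes the proof of the proposition.

\subsection{A fixed number of nucleations}\label{SectLIS}
\begin{prop}
Results~\ref{R1} and~\ref{R2}, and hence Results~\ref{R3} and~\ref{R4}, hold for permutations.
\end{prop}
\begin{proof}
The series \eqref{droplet} defines an entire function $\Phi(t)$. By Poissonization and the group integral of Rains~\cite{Rai98},
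\[
e^{t^2}\Phi(t)=\sum_{n\ge0}\Pb(\lambda_n\le H)\frac{t^{2n}}{n!}=\int_{U(H)}e^{t\Tr(U+U^*)}\,\dx U,
\]
with $\dx U$ the Haar probability measure. As $\Tr(U+U^*)$ is real, the modulus of this function at $t$ is at most its value at $\Re t$, which is at most $e^{(\Re t)^2}$. This bound takes the place of the tameness hypothesis.

Let $\delta=n^{-1/6}$, $s=\delta(H-2\sqrt n)$ and
\[
t_v=\sqrt n\,e^{\I\delta^3v/2},\qquad\varpi(v)=\exp\bigl(n(e^{\I\delta^3v}-1-\I\delta^3v)\bigr).
\]
Cauchy's formula in the variable $t^2$, applied to $e^{t^2}\Phi(t)$ and to $e^{t^2}$, gives
\begin{equation}\label{dePois}
\Pb(\lambda_n\le H)=\int\Phi(t_v)\varpi(v)\,\dx v\Big/\int\varpi(v)\,\dx v,
\end{equation}
both integrals being over $|v|\le\pi\sqrt n$. Both integrands have modulus at most $e^{-n\sin^2(\delta^3v/2)}\le e^{-v^2/\pi^2}$. Up to $\Or(\e^\infty)$ we may thus restrict to $|v|\le R$, in the notation of the proof of Proposition~\ref{PropMain}.

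For such $v$ we have $|t_v-\sqrt n|\le R$. Replacing $t=\sqrt n$ by $t_v$ in \eqref{droplet} costs at most $e^{CR\delta(1+|Y_i|)}$ per variable. Since $R\delta=o(\alpha)$, the bound \eqref{apriori} survives. Steps 1--3 therefore apply to $\Phi(t_v)\varpi(v)e^{v^2/2}$, uniformly in $v$, once we add to $\cH(u)$ the terms
\[
2u^{-3}\bigl(e^{\I u^3v/2}-1\bigr)\sum_{m\ \rm odd}\frac{u^mP_m}{m!}+u^{-6}\bigl(e^{\I u^3v}-1-\I u^3v\bigr)+\frac{v^2}2=\I uvP_1+\Or(u^3).
\]
Their coefficient of $u^j$ is again at most $(C_0R^5)^j$ and has weight at most $j$. It is a rational polynomial in $\I v$ and the $P_m$, of parity $(-1)^j$ in $v$.

Integration against $e^{-v^2/2}$ now removes the odd orders and leaves rational coefficients, up to the common factor $\sqrt{2\pi}$. The monomials containing no $P_m$ give $F$ times the expansion of the denominator in \eqref{dePois}. So the quotient satisfies \eqref{window}, with operators of the form stated in Result~\ref{R2}. The term $\I uvP_1$ changes $B$ from $-\frac1{10}$ to $-\frac1{10}-\frac12$. Step 4 applies because $\lambda_n\le n$ gives (B).
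\end{proof}

\section{PASEP}\label{SectPASEP}
\begin{prop}\label{PropPASEP}
Properties {\rm(A)} and {\rm(B)} hold for PASEP with step initial condition, with constants independent of $p\in(\frac12,1]$ and $\xi\in[0,1)$.
\end{prop}

This is the last ingredient of Results~\ref{R1}--\ref{R4}. Before proving it we draw two consequences.

\begin{cor}\label{CorTag}
Fix $p$ and let $t\to\infty$ with $n/t$ in a compact subset of $(0,1)$. Put $\hat\rho=\sqrt{(n-a_1)/t}$, and let $\hat\xi,\hat\chi,\hat\delta$ be the values of $\xi,\chi,\delta$ at $\rho=\hat\rho$. Then Results~\ref{R1} and~\ref{R4} hold for
\[
\hat X=\hat\rho\,\hat\delta\,\bigl(\hat\xi t-\tfrac12-x_n(t/\gamma)\bigr),\qquad\Delta=\hat\rho\,\hat\delta,
\]
with constants depending also on $p$ and on the compact set. The operators again have polynomial coefficients. They satisfy \eqref{L23} with $A=(23-10\hat\xi-\hat\xi^2)/240$ and $B=a_2/2-(2+\hat\xi^2)/40$.
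\end{cor}
\begin{proof}
For $x\in\Z$ let $u=\hat\rho\hat\delta(\hat\xi t-x)$. Then $\{\hat X<u\}=\{N\ge n\}=\{X<s\}$, where
\[
\rho=\hat\rho+d,\qquad d=\frac{\hat\chi^2\hat\delta^2u}{2\hat\rho},\qquad s=\delta t(\rho^2-\hat\rho^2)=u\Bigl(1+\frac d{2\hat\rho}\Bigr)\Bigl(\frac\chi{\hat\chi}\Bigr)^{-2/3}.
\]
The quantities $s/u$, $\delta/\hat\delta$ and $\xi$ are analytic in $d$. For $|u|\le t^{1/3}$ we expand $F^{[m]}(s)$ in $d$ and bound the remainder by \eqref{TWtails}. This gives \eqref{CDF} for $\hat X$ in that range, for every $m$. Since
$s=u+\frac1{48}(1+\hat\xi)(3-5\hat\xi)u^2\hat\delta^2+\Or(|u|^3\hat\delta^4)$,
the stated value of $A$ follows.

It also follows that $\Pb(|\hat X|>t^{1/3}-1)=\Or(t^{-\infty})$. The number of jumps of the particle is dominated by a Poisson variable of mean $t/\gamma$, so this event is negligible as in Step 4 above. Finally, $\Delta$ is of order $t^{-1/3}$, so taking differences in \eqref{CDF} at order $m+2$ gives \eqref{TV} at order $m$.
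\end{proof}

\begin{remark}
Table~1 of~\cite{FF11} reports $10^6$ runs of TASEP at $t=1000$. For step initial condition and $n=250$, the limit law has mean $-1.7711$ and variance $0.813$. Formula \eqref{MeanVar} corrects these to $-1.7951$ and $0.841$, and the measured values are $-1.7949$ and $0.842$. For alternating initial condition it gives $X/2$ the mean $-0.6053$ and the variance $0.4030$, against the measured $-0.60495$ and $0.4027$. All four differences are within one standard error.
\end{remark}

\begin{proof}[Proof of Result~\ref{R5}]
Take $x=0$ and $t=\gamma^{-3}T$, so that $\e=(16/T)^{1/3}$, and let $\gamma\to0$. By~\cite{ACQ11},
\[
-\frac\kappa2\,h+\frac T{2\gamma^2}+\frac T8-\ln(2\gamma)\to\ln\mathcal Z(T,0)
\]
in distribution. We have $\kappa=2\gamma+\frac23\gamma^3+\Or(\gamma^5)$, $\delta/\kappa\to(2/T)^{1/3}$ and, classically, $\kappa a_1+\ln\kappa\to\gamma_{\rm E}$. Hence $X$ converges in distribution to $X_T$. Recall that $L_j$ has degree at most $j$ when $a_m$ has degree $m$. By \eqref{amlimit}, $\widetilde L_j=\lim\kappa^jL_j$ exists, and $\widetilde L_2=\frac{\pi^2}{12}\partial_s^2$. Now pass to the limit in \eqref{CDF}.
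\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropPASEP}]
The points of $I^*$ are $s=\delta(\rho^2t+a_1-n)$ with $n\in\Z$, and $\{X<s\}=\{N\ge n\}$. As $\rho\le\frac12$, we have $\delta^{-3}\le\rho^2t\le4\delta^{-3}$. In particular $n\ge1$ when $|s|\le1/\delta$. For $\eta\le\delta$ we also have $\eta\le\gamma$ and $4\eta\le\kappa$.

\emph{Step 1: the formula.} Let $\tau>0$ and $G(u)=e^{tu/(1-u)}(1-u)^xu^n$. Reflected in the origin, the formula of Tracy and Widom~\cite[Section~V and Lemma~4]{TW09} reads
\begin{gather*}
\Pb(N\ge n)=\oint\frac{\dx\mu}{2\pi\I\mu}\,(\mu;\tau)_\infty\det(1+\mu J),\\
J(v,v')=\oint\frac{\dx u}{2\pi\I}\,\frac{G(u)}{G(v')}\,\frac{f(\mu,u/v')}{v'(u-v)},\qquad f(\mu,u)=\sum_{j\in\Z}\frac{\tau^ju^j}{1-\mu\tau^j}.
\end{gather*}
Here $\mu$ runs over a circle with $\tau<|\mu|<1$. We may take $|u|=e^\eta$, and let $J$ act on $|v|=e^{-\eta}$ with the measure $\dx v/(2\pi\I)$.

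Substitute $u=-\frac\rho{1-\rho}e^z$ and $v=-\frac\rho{1-\rho}e^w$. Then $u/(u-1)=\rho+\chi y(z)$, and therefore
\[
\frac{\dx}{\dx z}\ln G=t\chi^2y(z)^2+n-\rho^2t=\delta^{-3}\Psi'(z)+a_1-s/\delta .
\]
Put $g_\mu(z)=-\mu f(\mu,e^z)$. Expanding the Fredholm determinant with Andr\'eief's identity, we obtain the series \eqref{curved} on the vertical contours $\Re z_i=r(\pi)+\eta$, $\Re w_i=r(\pi)-\eta$, with
\begin{equation}\label{Vmu}
V_k=\frac{e^{a_1S}}{k!^2}\det\Bigl[\frac1{1-e^{w_j-z_i}}\Bigr]\oint\frac{\dx\mu}{2\pi\I\mu}\,(\mu;\tau)_\infty\det[g_\mu(z_i-w_j)].
\end{equation}
Hadamard's inequality justifies the interchanges. The first determinant is $e^{S/2}\D_0$, so by Lemma~\ref{LemFrob} this is the $V_k$ of \eqref{curved}.

For $\tau=0$ we let $\tau\downarrow0$ with $n,x,t,\eta$ fixed and $|\mu|=\frac12$. The left side is continuous in $p$. The entries in \eqref{Vmu} stay bounded, so dominated convergence applies on the right.

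\emph{Step 2: the contours.} Let $\Lambda=\kappa\Z+2\pi\I\Z$, or $\Lambda=2\pi\I\Z$ if $\tau=0$. The $k$th integrand is holomorphic on $(\C/2\pi\I\Z)^{2k}$, except where a variable equals $z_*$ or some $z_i-w_j$ lies in $\Lambda$. Move all contours together, through the curves
\[
\theta\mapsto(1-b)\,r(\pi)+b\,r(\theta)\pm\eta+\I\theta,\qquad0\le b\le1 .
\]
They avoid $z_*$. If $z_i$ and $w_j$ have the same imaginary part, then $z_i-w_j=2\eta\notin\Lambda$. So no singularity is met, and \eqref{curved} holds on $\Gamma_\pm$.

Let $d(u)$ be the distance from $u$ to $\Lambda$. We claim that for $z\in\Gamma_+$ and $w\in\Gamma_-$, with imaginary parts $\theta$ and $\theta'$,
\begin{equation}\label{dist}
d(z-w)\ge c\,\eta\,e^{-|r(\theta)|}.
\end{equation}
This is clear unless $|\theta-\theta'|\le c\eta e^{-|r(\theta)|}$ modulo $2\pi$. In that case $|r'|\le Ce^{|r|}$ gives $|r(\theta)-r(\theta')|\le\eta$. Then $\Re(z-w)\in[\eta,3\eta]$, and so $d(z-w)\ge\eta$.

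\emph{Step 3: the bound on $V_k$.} For $\tau=0$, \eqref{boundV} follows from $|E_0(u)|\ge c\,d(u)$, \eqref{dist} and Hadamard's inequality. For $\tau>0$ we take in \eqref{Vmu} the contour $\mathcal C$ of Lemma~\ref{LemG}, and write $M=1+|\mu|/\gamma$. The entries of the first determinant are at most $C(1+1/d(z_i-w_j))$. By \eqref{dist}, \eqref{boundg} and Hadamard's inequality, the product of $e^{a_1S}$ and the two determinants has modulus at most
\[
k^kM^{k/2}\,e^{b(\mu)\Re S}\prod_{i=1}^{2k}\bigl(C\eta^{-1}e^{C|r(\theta_i)|}\bigr),\qquad b(\mu)=a_1+\kappa^{-1}\ln|\mu| .
\]
The two terms of $b(\mu)$ nearly cancel when $|\mu|$ is of order $\gamma$. Indeed, comparing the sum $a_1$ with an integral gives
\begin{equation}\label{a1}
0\le\kappa a_1+\ln(1-\tau)\le1 .
\end{equation}
On $\mathcal C$ we have $\frac14\le|\mu|/(1-\tau)\le M\le3/\gamma$. Hence $|b(\mu)|\le C\gamma^{-1}(1+\ln M)\le C\gamma^{-2}$. Now $|\Re S|\le2k\eta+\sum_i|r(\theta_i)|$ and $\eta\le\e\gamma$, so for small $\e$
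\[
e^{b(\mu)\Re S}\le(eM)^{k/4}\prod_{i=1}^{2k}e^{C\gamma^{-2}|r(\theta_i)|}.
\]
By \eqref{boundPoch}, the integral of $|(\mu;\tau)_\infty|\,M^{3k/4}$ against $|\dx\mu|/|\mu|$ is at most $C^kk^{3k/4}$. Since $k^{7k/4}/k!^2\le C^kk^{-k/4}$, this proves \eqref{boundV}, and with it (A).

\emph{Step 4: property {\rm(B)} for $\tau=0$.} Here $N\ge n$ means that the last passage time across an $n\times(n+x)$ array of independent unit exponential weights is at most $t$, see~\cite{Joh00}. As $x\ge0$, an array of size $jn\times(jn+x)$ contains $j$ disjoint arrays of size $n\times(n+x)$. Therefore $\Pb(N\ge jn)\le\Pb(N\ge n)^j$. For $n=\lceil5\delta^{-3}\rceil$ we have $\Pb(N\ge n)\le\frac12$ by \eqref{outside}, which used (A) only. This gives (B). So Result~\ref{R1} holds for TASEP, and in particular all moments of its rescaled variable are uniformly bounded.

\emph{Step 5: property {\rm(B)} for $\tau>0$.} Lemma~\ref{LemBound} with $\alpha=1$ gives $\Pb(X>s)\le Ce^{-2s}$ for $0\le s\le c/\delta$. Also $X\le\delta(\rho^2t+a_1)\le C\delta^{-2}$ by \eqref{a1}. Hence the positive part of $X$ has uniformly bounded moments.

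For the negative part we compare with TASEP. Borodin and Olshanski~\cite{BO17} proved that for $x\ge0$ there is a random set $\mathcal L\subset\{0,1,2,\dots\}$, the discrete Laguerre ensemble, whose law depends on $x$ and $t$ but not on $\tau$, such that
\[
\E\,\frac1{(-\mu\tau^N;\tau)_\infty}=\E\prod_{l\in\mathcal L}\frac1{1+\mu\tau^l},\qquad\mu>0 .
\]
Let $N^0$ and $X^0$ be the TASEP variables with the same $x$ and $t$. Taking $\mu=\tau^{1/2-n}$ and $\tau\to0$ shows that $\min\mathcal L$ has the law of $N^0$.

Now take $\mu=(1-\tau)\tau^{-n}$. On $\{N\ge n\}$ we have $(-\mu\tau^N;\tau)_\infty\le e$. Keeping only the factor $l=\min\mathcal L$ on the right, we get
\[
\Pb(X<s)=\Pb(N\ge n)\le e\,\E\,\frac1{1+(1-\tau)\tau^{N^0-n}} .
\]
By \eqref{a1}, $(1-\tau)\tau^{N^0-n}\ge\tau^{N^0-n+a_1}\ge e^{\kappa(X^0-s)/\delta}$, and $\kappa/\delta\ge2$. For negative $s\in I^*$ it follows that
\[
\Pb(X<s)\le e\,\Pb(X^0<s/2)+e^{1-|s|}.
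\]
By Step 4, the negative part of $X$ has uniformly bounded moments too.
\end{proof}

\appendix
\section{The contours}\label{AppContour}
\begin{proof}[Proof of Lemma~\ref{LemContour}]
For PNG take $r=0$ and use $\Re\Psi(\pm\eta+\I\theta)=\pm2(\sinh\eta\cos\theta-\eta)$. Now let $\Psi$ be given by \eqref{Psi}, with $0\le\xi<1$, and put $U=\Re\Psi$. By conjugation and continuity it suffices to treat $0<\theta<\pi$. The symbol $\asymp$ denotes comparability with absolute constants.

\emph{Step 1: a sector.} The map $z\mapsto y$ sends the strip $0<\Im z<\pi$ onto the upper half-plane, with
\[
e^z=\frac{1+(1-\rho)y}{1-\rho y},\qquad y'=(1+(1-\rho)y)(1-\rho y)=1+\xi y-\chi y^2 .
\]
Write $y=Re^{\I\varphi}$, and let $\Sigma$ be the sector $\pi/4\le\varphi\le3\pi/4$. In $\Sigma$ the two factors of $y'$ have moduli $\asymp1+R$ and $\asymp1+\chi R$. Hence
\begin{equation}\label{inSigma}
e^{\Re z}\asymp\frac{1+R}{1+\chi R},\qquad\Im z\asymp\min\{R,1\}\qquad\text{in }\Sigma .
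\end{equation}
Define
\[
\Theta(R)=\frac{1+\chi R^2}{(1+R)(1+\chi R)},\qquad\Omega(R)=\frac{R^3\,\Theta(R)}{(1+R)(1+\chi R)} .
\]
From $(1+\chi R)^2\le2(1+\chi R^2)$ we get
\begin{equation}\label{ThOm}
\Theta\ge\frac{1+\chi R}{2(1+R)},\qquad R^2\Theta\ge\Omega\ge\frac{R^3}{2(1+R)^2}.
\end{equation}
Since $\dx\Psi/\dx y=y^2/y'$,
\[
\partial_RU=R^2\,|y'|^{-2}\bigl(\cos3\varphi+\xi R\cos2\varphi-\chi R^2\cos\varphi\bigr).
\]
The bracket equals $-(1+\chi R^2)/\sqrt2$ at $\varphi=\pi/4$, and its opposite at $\varphi=3\pi/4$. Integrating from $0$, we obtain
\begin{equation}\label{rays}
U\le-c\,\Omega(R)\ \text{ at }\varphi=\pi/4,\qquad U\ge c\,\Omega(R)\ \text{ at }\varphi=3\pi/4 .
\end{equation}
In $\Sigma$ we have $|\partial_\varphi U|\le R^3/|y'|\le C\Omega/\Theta$. So a point where $|U|$ is less than half of the bound in \eqref{rays} has angular distance at least $c\Theta$ from both rays. Thus at every point of $\Sigma$,
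\begin{equation}\label{dicho}
|U|\ge c\,\Omega(R)\qquad\text{or}\qquad\Re y^2\le-cR^2\Theta(R).
\end{equation}

\emph{Step 2: the curve.} The line $\Im z=\theta$, run from left to right, is mapped to a circular arc from $-1/(1-\rho)$ to $1/\rho$. The arc meets each ray from the origin once. It enters $\Sigma$ with $U>0$ and leaves it with $U<0$. In between, $U$ is strictly decreasing, because its horizontal derivative is $\Re y^2$. Let $r(\theta)+\I\theta$ be the unique zero of $U$ on this piece. For $\xi=0$ it is $\I\theta$.

By the implicit function theorem and \eqref{inSigma}--\eqref{dicho},
\[
|r'|\le R^2/|\Re y^2|\le C/\Theta\le Ce^{r},\qquad c\le e^r\le C/\chi .
\]
As $\theta\uparrow\pi$, the part of the arc in $\Sigma$ goes to infinity, so $r(\theta)+\I\theta\to z_*$. For small $\theta$, \eqref{inSigma} and $y=z+\Or(z^2)$ give $|r|\le\frac32\theta$. Then $U=0$ reads $r(r^2-3\theta^2)=\Or(\theta^4)$, whence $|r|\le C\theta^2$.

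\emph{Step 3: the inequality \eqref{descent}.} If $\theta\le\theta_0$, a small absolute constant, then $\Re\Psi'(r+u+\I\theta)\le-\theta^2/2+Cu^2$ for small real $u$. Integrating in $u$ gives \eqref{descent}.

Let $\theta\ge\theta_0$. As $e^r\ge c(\theta^2+|r|)$, it suffices to show that $\mp U\ge c\eta e^r$ at the endpoint $z_2$ of the segment from $r+\I\theta$ to $z_2=r\pm\eta+\I\theta$. At points of the segment with $y\in\Sigma$, \eqref{inSigma} gives $R\ge ce^r$. So $R^2\Theta\ge\Omega\ge ce^r$ there, by \eqref{ThOm}. If the segment stays in $\Sigma$, the claim follows from \eqref{dicho} and the monotonicity of $U$.

Otherwise the segment leaves $\Sigma$ at a point $z_1$. With $R_1=|y(z_1)|$, \eqref{rays} gives $\mp U(z_1)\ge c\,\Omega(R_1)$. Fix a large absolute constant $K$, and then take $\eta$ small in terms of $K$.

Suppose $\chi R_1\le K$. Then $|y'|\le C_K|y|$ while $R_1/2\le|y|\le2R_1$, so $|y|$ stays in this range up to $z_2$. The function $\Re y^2$ vanishes at $z_1$. Its horizontal derivative is $2\Re(y+\xi y^2-\chi y^3)$, which has modulus at most $2|\Re y^2|+C_K\Omega(R_1)$. By Gronwall's inequality, $|\Re y^2|\le C_K\Omega(R_1)$ between $z_1$ and $z_2$. Hence $|U(z_2)-U(z_1)|\le C_K\eta\,\Omega(R_1)\le\frac12|U(z_1)|$, and the claim follows.

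Suppose $\chi R_1>K$. Put $v=\rho+\chi y=1/(1-e^{z_*-z})$. Then $v=(1+\Or(1/K))/(z-z_*)$ at $z_1$, so $|\arg\pm(z_1-z_*)|\le\pi/3$. The same holds at $z_2$, and $|z_2-z_*|\le3/K$. At $z_2$ we therefore have $|v|\ge K/4$ and $\pm\Re v\ge|v|/3$. Integrating \eqref{Psi} gives
\[
\chi^2\Psi=\rho-v+\rho^2\ln\frac v\rho-(1-\rho)^2\ln\frac{1-v}{1-\rho}=-v+\Or(\ln|v|).
\]
For $K$ large this yields $\mp U(z_2)\ge\chi^{-2}\ge ce^r$.
\end{proof}

\section{Theta function identities and bounds}
Here $0<\tau<1$ and $\vartheta(x)=(x;\tau)_\infty(\tau/x;\tau)_\infty$. The function
\[
g_\mu(u)=-\sum_{j\in\Z}\frac{\mu\tau^j}{1-\mu\tau^j}\,e^{ju},\qquad0<\Re u<\kappa,
\]
is continued meromorphically by the first of the following two classical identities. They are Ramanujan's summation and the Frobenius determinant formula; see~\cite[Section~4]{IS19}.
\begin{equation}\label{RamFrob}
g_\mu(u)=\frac{e^{-u/2}\,\vartheta(\mu e^u)}{\vartheta(\mu)\,E_\tau(u)},\qquad
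\det[g_\mu(z_i-w_j)]=e^{-S/2}\,\frac{\vartheta(\mu e^S)}{\vartheta(\mu)}\,\D_\tau(z,w).
\end{equation}
In particular $g_\mu(u+\kappa)=\mu\,g_\mu(u)$.

\begin{lem}\label{LemFrob}
On a circle with $\tau<|\mu|<1$,
\[
\oint\frac{\dx\mu}{2\pi\I\mu}\,(\mu;\tau)_\infty\det[g_\mu(z_i-w_j)]=e^{-S/2}\,\frac{(\tau e^S;\tau)_\infty}{(\tau;\tau)_\infty}\,\D_\tau(z,w).
\]
\end{lem}
\begin{proof}
By \eqref{RamFrob} we need the constant term in $\mu$ of $\vartheta(\mu e^S)/(\tau/\mu;\tau)_\infty$. With $(\tau;\tau)_j=\prod_{i=1}^j(1-\tau^i)$, the identities of Jacobi and Euler read
\[
\vartheta(x)=\frac1{(\tau;\tau)_\infty}\sum_{j\in\Z}\tau^{j(j-1)/2}(-x)^j,\qquad\frac1{(\tau/\mu;\tau)_\infty}=\sum_{j\ge0}\frac{(\tau/\mu)^j}{(\tau;\tau)_j}.
\]
So $(\tau;\tau)_\infty$ times the constant term is $\sum_{j\ge0}\tau^{j(j-1)/2}(-\tau e^S)^j/(\tau;\tau)_j=(\tau e^S;\tau)_\infty$.
\end{proof}

\begin{lem}\label{LemG}
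Let $\mathcal C$ be the boundary of the rectangle $-\gamma\le\Re\mu\le(1+\tau)/2$, $|\Im\mu|\le\gamma$. The circle in \eqref{Vmu} can be replaced by $\mathcal C$. For $\mu\in\mathcal C$ and $M=1+|\mu|/\gamma$,
\begin{align}
|(\mu;\tau)_\infty|&\le Ce^{-M/2},\label{boundPoch}\\
|g_\mu(u)|&\le C\,|\mu|^{\Re u/\kappa}\,e^{2|\Re u|}\Bigl(\frac1{d(u)}+\frac{\sqrt M}\gamma\Bigr),\label{boundg}
\end{align}
where $d(u)$ is the distance from $u$ to $\kappa\Z+2\pi\I\Z$.
\end{lem}
\begin{proof}
The contour encloses the same points of $\{0\}\cup\tau^\Z$ as the circle, and has distance at least $\gamma/2$ from this set. On it, $|1-\mu\tau^j|^2\le e^{-2\tau^j\Re\mu}(1+e^2\gamma^2\tau^{2j})$. Taking the product over $j\ge0$ gives $|(\mu;\tau)_\infty|\le Ce^{-\Re\mu/(1-\tau)}$, and \eqref{boundPoch} follows from \eqref{params}.

By quasi-periodicity it suffices to prove \eqref{boundg} for $|\Re u|\le\kappa/2$. Choose $l\in\Z$ such that $\nu=\mu\tau^l$ satisfies $\tau<|\nu|\le1$. Shifting the summation index and summing a geometric series, we get for $|\Re u|<\kappa$
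\[
e^{-lu}g_\mu(u)=\frac1{e^u-1}-\sum_{j\ge0}\frac{\nu\tau^j}{1-\nu\tau^j}\,e^{ju}+\sum_{j\ge0}\frac{\tau^{j+1}/\nu}{1-\tau^{j+1}/\nu}\,e^{-(j+1)u}.
\]
Here $|e^{lu}|\le|\mu|^{\Re u/\kappa}e^{|\Re u|}$, and the first term on the right is at most $C(1+1/d(u))$.

For $b\in\tau^\Z$ we have $|b-\mu|\ge\gamma/2$, and so $|b-\mu|/\max\{b,|\mu|\}\ge1/(2M)$. The $j$th denominator in either sum thus has modulus at least $\max\{1-\tau^j,1/(2M)\}$. Using the geometric mean of these two bounds for $j\ge1$, we see that each sum is at most $e^{|\Re u|}$ times
\[
2M+\sqrt{2M}\sum_{j\ge1}(e^{\kappa j}-1)^{-1/2}\le2M+\frac{\pi\sqrt{2M}}\kappa\le\frac{C\sqrt M}\gamma .
\]
The last step uses $M\le3/\gamma$ and $\kappa\ge2\gamma$.
\end{proof}

\end{document}
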